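\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Index one hypersurfaces in Ricci positive spheres]{Index one minimal hypersurfaces with large Betti numbers in spheres of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

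\begin{abstract}
We show that on the standard smooth sphere of any dimension $n+1\geq4$ there exist:
\begin{itemize}
\item[(i)] a non-collapsing sequence of metrics with $\Ric\geq n$ that admit embedded minimal hypersurfaces of Morse index one, bounded area and unbounded first Betti number;
\item[(ii)] an open set of metrics with $\Ric>0$, each of which admits immersed two-sided minimal hypersurfaces of Morse index one and unbounded first Betti number that are not multiple covers.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Variational methods produce minimal hypersurfaces whose Morse index is known, and one would like to deduce information on their topology. A conjecture of Schoen and Marques--Neves \cite{Ne14,ACS18} predicts that in a closed manifold $(M^{n+1},g)$ of positive Ricci curvature every closed embedded minimal hypersurface satisfies
\begin{equation}\label{EQ:conj}
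b_1(\Sigma)\leq C\,\mathrm{index}(\Sigma),\qquad C=C(M,g).
\end{equation}
This holds in round spheres \cite{Sa10} and in the other compact rank one symmetric spaces \cite{ACS18}. For $n+1\leq7$, A.~Song \cite{So23} proved such an estimate with a constant that also depends on an area bound. For $n+1=3$, R.~Caniato \cite{Ca26} recently proved \eqref{EQ:conj} with $C=16$ for all orientable two-sided minimal immersions.

For $n+1\geq4$ the constant cannot be universal. D.~Maximo, P.~Reiser and D.~Semola \cite{MRS25} constructed closed manifolds $(M_k,g_k)$ of positive Ricci curvature containing embedded two-sided minimal hypersurfaces $\Sigma_k$ of index one with $b_1(\Sigma_k)\to\infty$. Their metrics are built from a short circle factor and come with no lower volume bound. Moreover, $b_2(M_k)\to\infty$. This leaves open whether the constant in \eqref{EQ:conj} is controlled by the topology of $M$, or by a non-collapsing assumption. Our main result is that it is not controlled by both together, even under an area bound.

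\begin{maintheorem}\label{T:A}
For $n+1\geq4$ there are constants $v(n),a(n)>0$ with the following property. For every $k\geq1$ there are a smooth metric $g_k$ on the standard sphere $S^{n+1}$ and an embedded two-sided minimal hypersurface $\Sigma_k\subset(S^{n+1},g_k)$ such that:
\begin{itemize}
\item[i)] $\Ric_{g_k}\geq n\,g_k$ and $\vol(S^{n+1},g_k)\geq v(n)$;
\item[ii)] $\Sigma_k$ has index one, nullity zero and area at most $a(n)$;
\item[iii)] $\Sigma_k$ is diffeomorphic to $\#_k(S^1\times S^{n-1})$, so that $b_1(\Sigma_k)=k$.
\end{itemize}
\end{maintheorem}

If self-intersections are allowed, then the metric can be fixed as well.

\begin{maintheorem}\label{T:B}
For $n+1\geq4$ there is a non-empty $C^\infty$-open set of metrics of positive Ricci curvature on $S^{n+1}$, each of which admits two-sided minimal immersions $\iota_j\colon\Sigma_j^n\to S^{n+1}$ of closed connected manifolds such that:
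\begin{itemize}
\item[i)] $\iota_j$ has index one and nullity zero;
\item[ii)] $\iota_j$ is injective outside a set of measure zero;
\item[iii)] $b_1(\Sigma_j)\to\infty$, and the area of $\iota_j(\Sigma_j)$ tends to infinity.
\end{itemize}
\end{maintheorem}

Thus \eqref{EQ:conj} is false for immersions in every dimension $n+1\geq4$, even when multiple covers are excluded. By \cite{Ca26}, neither theorem holds for $n+1=3$. Immersed index one hypersurfaces of unbounded area were found by Marques and Neves \cite{MN26} under topological hypotheses on $M$, such as enlargeability, which the sphere does not satisfy. The immersions in Theorem \ref{T:B} are not embeddings, and we do not settle the conjecture for embedded hypersurfaces in a fixed metric.

The hypersurfaces of \cite{MRS25} are totally geodesic, and this forces the ambient topology to grow. Indeed, a connected two-sided totally geodesic $\Sigma$ in a closed manifold $M$ with $\Ric>0$ divides $M$ into two pieces, which have $b_1=0$ by the Bochner formula. The Mayer--Vietoris sequence then gives $b_1(\Sigma)\leq b_2(M)$. We therefore have to produce a non-zero second fundamental form $A$ which creates topology but no index.

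We construct the two sides $X_1,X_2$ of $\Sigma_k$ separately. The side $X_1$ is a ball with $k$ thin $1$-handles, and $X_2$ is a thin slab over an $n$-disc with $k$ holes. The key step is Lemma \ref{L:handle}: a neck of length comparable to $\ell$ and radius comparable to $\delta\ell$ can be filled on both sides with positive Ricci curvature so that it is minimal and $|A|\leq C\delta/\ell$. For small $\delta$, independent of $k$, a Hardy inequality absorbs the term $|A|^2$ in the Jacobi operator. For Theorem \ref{T:B} we pass to covers of $\Sigma_2$ modelled on expander graphs, and change the metric once so that one sheet of each cover is pushed away from the others.

Several ingredients come from earlier work. Controlling the index by prescribing the normal Ricci curvature is the idea of \cite{MRS25}; see also Chodosh--Li--Stryker \cite[Appendix B]{CLS}, who use non-amenable covers to obtain stable immersions. The slab is a variant of one half of the Sha--Yang construction \cite{SY91} used in \cite{MRS25}. To make room for the handles without collapsing we adapt Perelman's punctured sphere and neck \cite{Pe97}, with slowly varying cross-sections as in Colding--Naber \cite{CN13}. The comparison between the spectra of covers and of graphs goes back to Brooks \cite{Br86}. We prove the versions of these tools that we need.

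Our metrics have no uniform lower bound on the sectional curvature built into them, which suggests the following.

\begin{question}
Is the first Betti number of an embedded index one minimal hypersurface in $S^{n+1}$ bounded uniformly over all metrics of positive sectional curvature?
\end{question}

Section \ref{S:prel} contains the deformation results. Theorems \ref{T:A} and \ref{T:B} are proved in Sections \ref{S:A} and \ref{S:B}. Appendix \ref{S:app} proves the form of Perelman's gluing lemma that we use.

\section{Preliminaries}\label{S:prel}

We write $ds_m^2$ for the unit round metric on $S^m$, and $\Ric>\kappa$ for $\Ric>\kappa g$. For a metric $dt^2+g_t$ on a cylinder over $S$, the second fundamental form of a slice with respect to $\partial_t$ is $\II=\frac12g_t'$. With this sign, a Euclidean ball has $\II>0$ for the outward normal. We have
\begin{equation}\label{EQ:Ric}
\begin{aligned}
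\Ric(\partial_t,\partial_t)&=-\tfrac12\tr g_t''+|\II|^2,\\
\Ric(\partial_t,\cdot)|_{TS}&=\Div\II-d\tr\II,\\
\Ric|_{TS}&=\Ric^{g_t}-\tfrac12g_t''+2\II^2-(\tr\II)\II.
\end{aligned}
\end{equation}
The Ricci tensor of a warped product $\gamma+f^2ds_j^2$ is block diagonal. On the base, and on unit vectors tangent to the fibre, it equals respectively
\begin{equation}\label{EQ:warped}
\Ric^\gamma-j\,\frac{\Hess f}{f}\qquad\text{and}\qquad-\frac{\Delta f}{f}+(j-1)\frac{1-|\nabla f|^2}{f^2}.
\end{equation}

We will smooth several metrics simultaneously, so we need Perelman's gluing lemma with an explicit formula. Fix an even smooth function $\varrho\geq0$ of integral one, supported in $[-1,1]$ and non-increasing on $[0,1]$, and set $\varrho_e(t)=e^{-1}\varrho(t/e)$ for $e>0$.

\begin{lemma}\label{L:glue}
Let $S$ be closed and let $dt^2+g_t$ be a continuous metric on $[-a,a]\times S$ which is smooth with $\Ric>\kappa$ on each of the closed halves $\{\pm t\geq0\}$. Suppose that $g'_{0^-}\geq g'_{0^+}$. Let $\zeta\colon(-a,a)\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$, and put
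\[
g^e_t=(1-\zeta(t))\,g_t+\zeta(t)\,(\varrho_e*g)_t,
\]
with convolution in $t$. Then $dt^2+g_t^e$ is smooth, converges uniformly to $dt^2+g_t$ as $e\to0$, and has $\Ric>\kappa$ for all small $e$.
\end{lemma}

The proof is in Appendix \ref{S:app}. The formula preserves symmetries acting on $S$, and it commutes with restriction to submanifolds of $S$.

Recall that for each $e>0$ there is a smooth \emph{logarithmic cutoff} $\chi_e\colon[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[e,\infty)$, with $|t\chi_e'|+|t^2\chi_e''|\leq e$. The next result extends the deformation result of \cite[Section 2]{MRS25}, which treats the case $A=0$. The interpolation in its proof is that of \cite{Wr02,BH22}.

\begin{proposition}\label{P:prescribe}
Let $X_1,X_2$ be compact $(n+1)$-manifolds with $\Ric>\kappa$ and the same boundary $(\Sigma,h)$. Suppose that their outward second fundamental forms are $A$ and $-A$, where $\tr A=0$. Let $q\in C^\infty(\Sigma)$ satisfy
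\begin{equation}\label{EQ:q}
q>\kappa,\qquad(q-\kappa)\big(\scal^h+|A|^2+q-n\kappa\big)>n|\Div A|^2.
\end{equation}
Then $X_1\cup_\Sigma X_2$ has a smooth metric with $\Ric>\kappa$, equal to the given ones outside an arbitrarily small neighbourhood of $\Sigma$, in which $\Sigma$ is minimal with induced metric $h$ and Jacobi operator $\Delta_h+|A|^2+q$.
\end{proposition}

\begin{proof}
In the normal collars of $\Sigma$, the given metric $g$ has the form $dt^2+h+2tA+O(t^2)$ on both sides. Set
\[
\mu=\tfrac1n(\scal^h+|A|^2+q),\qquad\tilde g=dt^2+h+2tA+t^2(\Ric^h+2A^2-\mu h).
\]
By \eqref{EQ:Ric}, the normal, mixed and tangential parts of $\Ric^{\tilde g}$ at $t=0$ are $q$, $\Div A$ and $\mu h$. Thus \eqref{EQ:q} gives $\Ric^{\tilde g}>\kappa$ along $\Sigma$, and hence near $\Sigma$.

The metric $g+\chi_e(|t|)(\tilde g-g)$ is smooth, since it equals $\tilde g$ near $\Sigma$. As $\tilde g-g=O(t^2)$, its $1$-jet is $o(1)$-close to that of $g$ as $e\to0$, and its second derivatives are $(1-\chi_e)\partial^2g+\chi_e\partial^2\tilde g+o(1)$. Its Ricci tensor is therefore $(1-\chi_e)\Ric^g+\chi_e\Ric^{\tilde g}+o(1)$, which exceeds $\kappa$ for small $e$.
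\end{proof}

The next two lemmas provide a version of Perelman's neck with a definite lower Ricci bound. Put $\sn r=2\sin(r/2)$.

\begin{lemma}\label{L:tube}
Let $g_\tau$, $\tau\in[0,1]$, be a smooth family of metrics on a closed manifold $S$ of dimension $m\geq2$, with
\begin{equation}\label{EQ:path}
\Ric^{g_\tau}>m-1,\qquad\tr_{g_\tau}\partial_\tau g_\tau>0.
\end{equation}
Let $r_0\in(0,1]$ and $r_1=r_0\exp(-1/\varepsilon)$. For all small $\varepsilon>0$, the metric
\[
dr^2+\sn^2(r)\,g_{\varepsilon\log(r_0/r)}\qquad\text{on }[r_1,r_0]\times S
\]
has $\Ric>m/4$. The principal curvatures of its slices equal $\frac12\cot\frac r2+O(\varepsilon/r)$ and lie in $[\frac3{4r},\frac3{2r}]$.
\end{lemma}

\begin{proof}
With $P=\frac12g_\tau^{-1}\partial_\tau g_\tau$, the shape operator of a slice is $\frac12\cot\frac r2-\frac\varepsilon rP$. Since $1.8\leq r\cot\frac r2\leq2$, the last assertion follows. For a unit vector $v$ tangent to a slice, and the $g_\tau$-unit vector $\bar v=\sn(r)v$, formula \eqref{EQ:Ric} gives
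\begin{align*}
\Ric(\partial_r,\partial_r)&=\frac m4+\frac{\varepsilon}{r^2}\Big(r\cot\frac r2-1\Big)\tr P+O\Big(\frac{\varepsilon^2}{r^2}\Big),\\
\Ric(v,v)&=\frac m4+\frac{\Ric^{g_\tau}(\bar v,\bar v)-(m-1)}{\sn^2r}+O\Big(\frac\varepsilon{r^2}\Big),
\end{align*}
and $\Ric(\partial_r,v)=O(\varepsilon/r^2)$. Hence, for some $c>0$ independent of $\varepsilon$, the form $r^2(\Ric-\frac m4)$ has radial entry at least $c\varepsilon$, tangential block at least $c$, and mixed entries $O(\varepsilon)$. It is positive definite for small $\varepsilon$.
\end{proof}

\begin{lemma}\label{L:path}
Let $0<\sigma<1$ and $m\geq2$. Let $g_0=d\xi^2+R(\xi)^2ds_{m-1}^2$ be a smooth metric on $S^m$ with $\inf(-R''/R)>1$ and $\max R<\sigma^2$. Then $g_0$ is joined to $g_1=\sigma^2ds_m^2$ by a family
\[
g_\tau=a_\tau(\vartheta)^2d\vartheta^2+b_\tau^2\sin^2\vartheta\,ds_{m-1}^2
\]
satisfying \eqref{EQ:path}. The coordinate $\vartheta$ and the coefficients $a_\tau,b_\tau$ do not depend on $m$.
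\end{lemma}

\begin{proof}
Let $b=\max R$. The only critical point of $R$ is a non-degenerate maximum, so $R=b\sin\vartheta$ defines a smooth coordinate $\vartheta\in[0,\pi]$. Then $g_0=a(\vartheta)^2d\vartheta^2+b^2\sin^2\vartheta\,ds^2_{m-1}$, where $a$ is even and equal to $b$ at both endpoints. The radial sectional curvature $K$ of such a metric satisfies
\[
K=a^{-2}\Big(1+\frac{a'}a\cot\vartheta\Big),\qquad(a^{-2}\cos^2\vartheta)'=-K\sin2\vartheta.
\]
Suppose $K>1$. Integrating the second identity from $\pi/2$ gives $a\leq1$. Integrating it from the nearest endpoint gives $1-b^2a^{-2}\cos^2\vartheta>b^2\sin^2\vartheta$, which says that the remaining sectional curvatures also exceed $1$.

Set $a_\tau=a^{1-\tau}\sigma^\tau$ and $b_\tau=b^{1-\tau}\sigma^\tau$. These define smooth metrics. By the inequality of arithmetic and geometric means,
\[
K_\tau=a_\tau^{-2}\big(\tau+(1-\tau)a^2K\big)\geq K^{1-\tau}\sigma^{-2\tau}>1.
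\]
Finally, $\partial_\tau\log(a_\tau b_\tau^{m-1})=\log\frac\sigma a+(m-1)\log\frac\sigma b\geq\log\frac{\sigma^2}b>0$.
\end{proof}

We will shrink warping functions by means of the following profile.

\begin{lemma}\label{L:Phi}
For $\eta\in(0,1)$ there is a smooth concave function $\Phi_\eta$ on $[0,\infty)$ such that $\Phi_\eta(z)=z$ near $0$, $1-\eta\leq z\Phi_\eta'/\Phi_\eta\leq1$, and $\Phi_\eta(z)/z\to0$ as $z\to\infty$.
\end{lemma}

\begin{proof}
Let $\beta\colon[0,\infty)\to[0,\eta]$ be smooth, zero near $0$ and equal to $\eta$ on $[1,\infty)$. Define $\Phi_\eta(0)=0$ and $\Phi_\eta'(z)=\exp(-\int_0^z\beta(t)\,dt/t)$. Then $\Phi_\eta'$ decreases to $0$, while $z^\eta\Phi_\eta'$ is non-decreasing. Hence $z\Phi_\eta'\leq\Phi_\eta\leq z\Phi_\eta'/(1-\eta)$.
\end{proof}

\section{Proof of Theorem \ref{T:A}}\label{S:A}

Fix $n\geq3$. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$.

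We begin with the two fillings of a neck. Put
\[
\rho(s)=1+\frac{\sin^2s}{4n},\qquad N=[-1,1]\times S^{n-1},\qquad h_\delta=ds^2+\delta^2\rho(s)^2ds_{n-1}^2.
\]
Note that $\rho'>0$ on $(0,1]$ and that $\rho''<0$ for $\pi/4<|s|\leq1$. Let $S^n_+$ be a closed hemisphere. Let $D=\{0\leq s\leq1,\ 0\leq\theta\leq\pi\}$ be a half-disc in the unit $2$-sphere, with metric $\gamma_D=ds^2+\sin^2s\,d\theta^2$. We identify its diameter with $[-1,1]$. Then $N$ is a boundary face of both
\[
H_1=[-1,1]\times S^n_+\qquad\text{and}\qquad H_2=D\times S^{n-1}.
\]

\begin{lemma}\label{L:handle}
For all small $\delta>0$ there are metrics of positive Ricci curvature on $H_1$ and $H_2$ with the following properties:
\begin{enumerate}
\item[(i)] Both induce $h_\delta$ on $N$, and $\scal^{h_\delta}\geq\delta^{-2}$.
\item[(ii)] Their outward second fundamental forms along $N$ are $A$ and $-A$, where $\tr A=0$, $|A|+|\Div A|\leq C\delta$, and $A$ is supported in $\{|s|<0.9\}$.
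\item[(iii)] For $|s|\geq0.9$ they equal $ds^2+\delta^2\rho^2ds_n^2$ and $\gamma_D+\delta^2\rho^2ds_{n-1}^2$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\scal^{h_\delta}=(n-1)(n-2)(\delta\rho)^{-2}+O(1)\geq\delta^{-2}$ for small $\delta$.

Choose an even smooth function $\chi\geq0$, supported in $(-0.9,0.9)$, with $\chi>n\rho\rho''$ on $[-1,1]$. Let $v$ solve $\Delta v=-1$ on the unit hemisphere with $v=0$ on the boundary. Its outward normal derivative is a constant $-c_n$. On $H_1$ take the metric
\[
U^2ds^2+F^2ds_n^2,\qquad U=\exp(\delta^2\chi v),\quad F=\delta\rho\exp\Big(-\frac{\delta^2\chi v}{n-1}\Big).
\]
It induces $h_\delta$ on $N$, with outward second fundamental form
\[
A=-\delta\,\frac{c_n\chi}{\rho}\Big(ds^2-\frac1{n-1}\delta^2\rho^2ds_{n-1}^2\Big).
\]
This tensor is trace-free. Writing $\alpha=-\delta c_n\chi/\rho$, we have $\Div A=(\alpha'+n\alpha\rho'/\rho)\,ds$, which gives the bound in (ii).

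The slices $\{s\}\times S^n_+$ have unit normal $T=U^{-1}\partial_s$. They are umbilic with principal curvature $\mu=T(\log F)=\rho'/\rho+O(\delta^2)$, and this expansion can be differentiated. For a unit vector $X$ tangent to a slice, the Riccati, Codazzi and Gauss equations give
\begin{align*}
\Ric(T,T)&=-n(T\mu+\mu^2)-\frac{\Delta U}U=\frac{\chi-n\rho\rho''}{\rho^2}+O(\delta^2),\\
\Ric(T,X)&=-(n-1)X\mu=O(\delta),\\
\Ric(X,X)&=\Ric^{\mathrm{slice}}(X,X)-T\mu-n\mu^2-\frac{\Hess U(X,X)}U=\frac{n-1}{\delta^2\rho^2}+O(1).
\end{align*}
Here $\Delta$ and $\Hess$ are those of the slice. So $\Ric>0$ for small $\delta$.

Next choose $\psi\in C^\infty(D)$, supported in $\{s<0.9\}$, which vanishes on the diameter and has outward normal derivative $c_n\chi/\rho$ there. On $H_2$ take the metric
\[
\exp(2\delta\psi)\,\gamma_D+\delta^2\rho^2\exp\Big(-\frac{2\delta\psi}{n-1}\Big)ds_{n-1}^2.
\]
It induces $h_\delta$ on $N$, with outward second fundamental form $-A$. By \eqref{EQ:warped}, its Ricci curvature along the fibre is $(n-2)(\delta\rho)^{-2}(1+O(\delta))$. On the base its Ricci tensor is $\gamma_D-(n-1)\Hess\rho/\rho+O(\delta)$. The eigenvalues $\rho''$ and $\rho'\cot s$ of $\Hess\rho$ are at most $\frac1{2n}$. So again $\Ric>0$ for small $\delta$.
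\end{proof}

We now describe the sphere to which the handles will be attached. Write
\[
S^{n+1}=\{(x,y)\in\R^2\times\R^n:|x|^2+|y|^2=1\},\qquad f=|y|,
\]
and let $E=\{y_n=0\}$ and $E^+=E\cap\{x_1\geq0\}$. The round metric is $\gamma+f^2ds_{n-1}^2$, where $\gamma$ is the round metric on the $2$-dimensional hemisphere with coordinates $(x,f)$. For a function $\varphi$ with $\varphi(f)=f$ near $0$, consider the smooth metrics
\[
G=\gamma+\varphi(f)^2ds_{n-1}^2,\qquad G_E=G|_E=\gamma+\varphi(f)^2ds_{n-2}^2.
\]
They are invariant under the reflections in $x_1$ and in $y_n$. The distance $r$ from a point of the circle $\{y=0\}$ does not depend on $\varphi$.

\begin{lemma}\label{L:sphere}
There are $c_0,c_1>0$, depending only on $n$, with the following property. For all $\lambda\in(0,1)$ and $k\geq1$ there are points $p_1,\dots,p_k\in\{y=0\}$, a radius $r_0\in(0,1)$, a function $\varphi$ and a function $w\in C^\infty(E^+)$ such that:
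\begin{enumerate}
\item[(i)] $\lambda f\leq\varphi(f)\leq f$, and both $G$ and $G_E$ have $\Ric\geq3/2$.
\item[(ii)] The balls $B_{2r_0}(p_i)$ are disjoint and lie in $\{x_1>1/2\}$. Each $\partial B_{r_0}(p_i)$ has principal curvatures at most $\cot r_0$. Its induced metric is $\sn^2(r_0)(d\xi^2+R(\xi)^2ds_{n-1}^2)$, where $\inf(-R''/R)>1$ and $\max R<2\lambda$.
\item[(iii)] $w=x_1$ near $\partial E^+$, $w>0$ in the interior, and $w=c_1\cos r$ on $E\cap B_{2r_0}(p_i)$. With respect to $G_E$,
\[
\Hess w\leq w\,G_E,\qquad\Delta w\leq-c_0w.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct $w$, as a function of $x$, for the round metric $ds_n^2$ on $E^+$. Let $F$ be smooth and concave on $[0,1]$, with $F(z)=z$ near $0$, $F'>0$ on $[0,\frac34)$, and $F$ equal to a constant $c_1$ on $[\frac34,1]$. Then $\Hess F(x_1)\leq-x_1F'(x_1)\,ds_n^2$. On $\{x_1\geq\frac34\}$ we have $f^2<\frac12$, and so
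\[
\Delta f^2=2(n-1)-2(n+1)f^2>0.
\]
Let $\zeta$ be a smooth function equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. For small $b=b(n)>0$, the function $w_*=F(x_1)-b\,\zeta(x_1)f^2$ is then positive with $\Delta w_*<0$ on $\{x_1>0\}$, and it equals $x_1$ near the boundary. Decreasing $b$ if necessary, we obtain
\[
\Hess w_*\leq\tfrac12w_*\,ds_n^2,\qquad\Delta w_*\leq-3c_0w_*
\]
for some $c_0=c_0(n)\in(0,1]$.

Choose distinct points $p_i$ on the arc $\{y=0,\ x_1>\frac34\}$. The function $c_1\cos r$ agrees with $w_*$ to first order at $p_i$, and it satisfies the same two inequalities near $p_i$. Set $w=w_*+\chi_e(r)(c_1\cos r-w_*)$ near each $p_i$, and $w=w_*$ elsewhere. Up to an error $o(1)$ as $e\to0$, the Hessian of $w$ is a convex combination of the two Hessians. For small $e$ we therefore have $\Hess w\leq w\,ds_n^2$ and $\Delta w\leq-2c_0w$. Fix $r_0$ so small that the balls $B_{2r_0}(p_i)$ are disjoint, lie in $\{x_1>1/2\}$, and have $\chi_e(r)=1$ on them.

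Now take $\eta<\sin^2(r_0/2)$, so that $\eta<\frac14$, and set
\[
\varphi(f)=\lambda f+(1-\lambda)\,\mu\,\Phi_\eta(f/\mu),
\]
with $\mu>0$ so small that $\varphi(\sin r_0)\leq2\lambda\sin r_0$. Then $\varphi$ is concave, $0<\varphi'\leq1$, and $\alpha:=f\varphi'/\varphi\in[1-\eta,1]$. Since $\Hess^\gamma f=-f\gamma$, we have $\Hess^\gamma\varphi(f)\leq-\alpha\varphi\gamma$. For every $j\geq1$ the two expressions in \eqref{EQ:warped} are thus at least $1+j\alpha$ and $2\alpha$. This proves (i).

In polar coordinates on the base about $p_i$,
\[
G=dr^2+\sin^2r\,d\omega^2+\varphi(\sin r\sin\omega)^2ds_{n-1}^2,\qquad\omega\in[0,\pi].
\]
The principal curvatures at $r=r_0$ are $\cot r_0$ and $\alpha\cot r_0$. The induced metric has the stated form, with $\xi=\omega\cos(r_0/2)$ and $R=\varphi(\sin r_0\sin\omega)/\sn r_0$. Hence $\max R<2\lambda$ and $-R''/R\geq(1-\eta)/\cos^2(r_0/2)>1$. This proves (ii).

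Passing from the round metric to $G_E$ leaves the base block of $\Hess w$ unchanged and multiplies the fibre block by $\alpha$. Since $\Hess w/w$ is bounded, (iii) holds if $\eta$ is small enough.
\end{proof}

We can now assemble the two sides. Given a small $\delta$ and $k\geq1$, put
\[
\sigma=\tfrac12\delta\rho'(1),\qquad\lambda=\tfrac12\sigma^2,
\]
and apply Lemma \ref{L:sphere}. Remove from $(S^{n+1},G)$ the balls $B_{r_0}(p_i)$. To each resulting boundary sphere attach the \emph{tube} $[r_1,r_0]\times S^n$ given by Lemmas \ref{L:tube} and \ref{L:path}, with $\varepsilon$ small depending on $\delta$ and $k$. Do the same at the mirror images of the $p_i$ under $x_1\mapsto-x_1$, symmetrically.

The reflection in $y_n$ extends over the tubes. Its fixed set in a tube is the tube given by the same two lemmas for $m=n-1$, so it has $\Ric>1/2$. The free end of each tube is round of radius $\sigma\sn r_1$. Define $\ell$ by
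\begin{equation}\label{EQ:ell}
\ell\delta\rho(1)=\sigma\sn r_1,\qquad\text{that is,}\qquad\ell=\frac{\rho'(1)}{2\rho(1)}\sn r_1.
\end{equation}
Then $\ell\leq r_1\leq C\ell$, and $\ell\to0$ as $\varepsilon\to0$.

\emph{The side $X_1$.} Take the half $\{y_n\geq0\}$ of this space. Join the free end of each of the $k$ half-tubes in $\{x_1>0\}$ to its mirror image by a copy of $H_1$, with metric scaled by $\ell^2$. Call the result $X_1$, and its boundary $(\Sigma,h)$. Thus $\Sigma$ consists of the complement $E_0$ of $2k$ balls in $E$, of $2k$ tubes, and of $k$ necks $(N,\ell^2h_\delta)$. We denote the union of the necks by $\mathcal N$.

Let $Y\subset\Sigma$ be the half consisting of $E_0\cap E^+$, the $k$ adjacent tubes, and the half-necks $\{s\geq0\}$. It is an $n$-disc with $k$ open discs removed, and $\Sigma$ is its double. Hence $\Sigma\cong\#_k(S^1\times S^{n-1})$.

\emph{The side $X_2$.} Extend $w$ to the tubes of $Y$ by $w=c_1\cos r$. For small $\varepsilon$ we have $\ell\sin1<c_1\cos r_1$. By continuity there is then $\mu>0$ such that $\Psi(z)=\mu\Phi_{1/2}(z/\mu)$ satisfies $\Psi(c_1\cos r_1)=\ell\sin1$. Define a continuous function on $Y$ by
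\[
W=\ell\sin s\ \text{ on the half-necks},\qquad W=\Psi(w)\ \text{ elsewhere}.
\]
Let $X_2$ be $Y\times[0,\pi]$ with the metric $h+W^2d\theta^2$, where each interval over a point of $\partial Y$ is collapsed to a point. The part over a half-neck is a copy of $H_2$. There we replace the metric by $\ell^2$ times that of Lemma \ref{L:handle}, which changes nothing for $s\geq0.9$.

Near $\{x_1=0\}$, write $x_1=\sin t$. The metric of $X_2$ there is $dt^2+\sin^2t\,d\theta^2+h_t$ with $h_t$ even in $t$, so it is smooth. The boundary of $X_2$ is the double of $Y$, that is, $(\Sigma,h)$.

\begin{proposition}\label{P:metric}
Let $\delta>0$ be small depending on $n$, let $k\geq1$, and let $\varepsilon$ be small depending on $n,\delta,k$. For every $\kappa\in(0,c_0/4]$ there is a smooth metric on $X_1\cup_\Sigma X_2\cong S^{n+1}$ with $\Ric>\kappa$ and volume at least $c\lambda^{n-1}$, in which $\Sigma$ is minimal with Jacobi operator $\Delta+V$, where
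\begin{equation}\label{EQ:V}
\kappa\leq V\leq(n+1)\kappa+C\delta^2\ell^{-2}\,\mathbf 1_{\mathcal N}.
\end{equation}
The induced metric on $\Sigma$ lies between $\frac12h$ and $2h$.
\end{proposition}

\begin{proof}
\emph{The diffeomorphism type.} Let $X_1^+$ be the half of $X_1$ adjacent to $Y$. It is obtained from the quarter sphere $\{x_1\geq0,\ y_n\geq0\}$ by removing $k$ half-balls centred on its boundary and attaching collars to the new faces. After rounding corners, it is a standard disc. The part $\{\theta\leq\pi/2\}$ of $X_2$ is a collar of the face $Y$, pinched along $\partial Y$, so attaching it again gives a standard disc. The manifold $X_1\cup X_2$ is the double of this disc, and hence is the standard sphere.

\emph{The curvature of the pieces.} The rescaled copies of $H_1$ and $H_2$ have $\Ric>1$ once $\ell$ is small. The other pieces of $X_1$ have $\Ric>1/2$ by Lemmas \ref{L:tube} and \ref{L:sphere}. On the other pieces of $X_2$, the two blocks of the Ricci tensor are $\Ric^h-\Hess W/W$ and $-\Delta W/W$. By concavity of $\Psi$,
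\[
\frac{\Hess W}W\leq\frac{w\Psi'(w)}{\Psi(w)}\,\frac{\Hess w}w,\qquad\frac12\leq\frac{w\Psi'(w)}{\Psi(w)}\leq1.
\]
Over $E_0\cap E^+$ the two blocks are therefore at least $1/2$ and $c_0/2$. On a tube the slices are convex, so $\Hess w\leq-w\,dr^2$, and both blocks are at least $1/2$. Thus all pieces have $\Ric>c_0/4$.

\emph{Smoothing.} We check the hypothesis of Lemma \ref{L:glue}, in the direction of increasing $r$ and $s$.
\begin{itemize}
\item At $r=r_0$, the principal curvatures on the tube side are $\frac12\cot\frac{r_0}2+O(\varepsilon/r_0)$. For small $\varepsilon$ they exceed $\cot r_0$, and hence those on the other side. In the $\theta$-direction of $X_2$ they agree, because $W$ is the same function of $r$ on both sides.
\item At $r=r_1$, the principal curvatures on the neck side equal $\rho'(1)/(\ell\rho(1))=2/\sn r_1\geq2/r_1$, by \eqref{EQ:ell}. On the tube side they are at most $3/(2r_1)$. In the $\theta$-direction, $W$ is increasing on the neck side and decreasing on the tube side.
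\end{itemize}
Near these interfaces, $X_1$ and $X_2$ are halves of reflection-invariant cylinders with closed cross-sections $S^n$ and $S^{n-1}\times S^1$, and $\Sigma$ is the fixed set. Moreover, $h$ has positive Ricci curvature on both sides of each interface; on the neck side this uses $\rho''(1)<0$.

Apply Lemma \ref{L:glue} to both cylinders and to $\Sigma$, with the same cutoff of small support and the same small $e$. The smoothed metrics on $X_1$ and $X_2$ have $\Ric>c_0/4$. They induce the same metric on $\Sigma$, namely the smoothing of $h$. This metric has positive scalar curvature and lies between $\frac12h$ and $2h$. By reflection symmetry, both boundaries are totally geodesic outside the parts $\{|s|<0.9\}$ of the necks. On these parts, Lemma \ref{L:handle} shows that the second fundamental forms are $\pm A$, where
\[
\tr A=0,\quad|A|\leq C\delta\ell^{-1},\quad|\Div A|\leq C\delta\ell^{-2},\quad\scal\geq\delta^{-2}\ell^{-2}.
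\]

\emph{The normal Ricci curvature.} Let $\chi_1\colon\Sigma\to[0,1]$ be smooth, supported in $\mathcal N$ and equal to $1$ where $|s|\leq0.9$. Set
\[
q=(n+1)\kappa+\delta^2\ell^{-2}\chi_1.
\]
Outside the support of $A$, condition \eqref{EQ:q} holds because the scalar curvature is positive. On the support of $A$, the left-hand side of the second inequality in \eqref{EQ:q} is at least $\ell^{-4}$, and the right-hand side is at most $C\delta^2\ell^{-4}$. So Proposition \ref{P:prescribe} applies for small $\delta$, and $V=|A|^2+q$ satisfies \eqref{EQ:V}.

Finally, consider the complement of the $2k$ balls of radius $r_0$ in $\{y_n\geq0\}$. Its round volume is at least $c$, since the balls of radius $2r_0$ are disjoint. Its $G$-volume is therefore at least $c\lambda^{n-1}$, and we have changed $G$ only arbitrarily close to its boundary.
\end{proof}

It remains to estimate the index. Let $\hat\Sigma$ be obtained by cutting $\Sigma$ along the $k$ spheres $\{s=0\}$. For a function $u$ on $\hat\Sigma$, let $m(u)$ be its mean over $E_0$ with respect to the round measure.

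\begin{lemma}\label{L:Hardy}
If $\varepsilon$ is small depending on $n,\delta,k$, then every $u\in H^1(\hat\Sigma)$ satisfies
\begin{align}
\int_{\hat\Sigma}(u-m(u))^2&\leq C_\delta\int_{\hat\Sigma}|\nabla u|^2,\label{EQ:Poincare}\\
\ell^{-2}\int_{\mathcal N}(u-m(u))^2&\leq C\int_{\hat\Sigma}|\nabla u|^2.\label{EQ:Hardy}
\end{align}
Here $C_\delta$ depends only on $n$ and $\delta$, and $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We may use the unsmoothed metric $h$ and assume $m(u)=0$. First give $E_0$ the round metric. The annuli $B_{2r_0}\setminus B_{r_0}$ are disjoint, so $u|_{E_0}$ extends to $E$ with Dirichlet energy increased by a factor at most $C$. Apply the Poincar\'e inequality on $E$ and the scale-invariant trace inequality on each annulus. By Lemma \ref{L:sphere}(i) we can then return to $G_E$, and we obtain
\begin{equation}\label{EQ:bulk}
\int_{E_0}u^2+r_0\int_{\partial E_0}u^2\leq C_\delta\int_{E_0}|\nabla u|^2.
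\end{equation}

Each component of $\hat\Sigma\setminus E_0$ consists of a tube and a half-neck. Put $r=r_1-\ell(1-s)$ on the half-neck, so that the component is parametrised by $(r,z)\in[r_1-\ell,r_0]\times S^{n-1}$. Write its volume form as $J(r,z)\,dr\,dz$. The function $J$ is non-decreasing in $r$. On the tube, Lemma \ref{L:tube} and $n-1\geq2$ give $\partial_r\log J\geq\frac3{2r}$. Hence
\begin{equation}\label{EQ:J}
J(t,z)\geq(t/r_1)^{3/2}J(r,z)\qquad\text{for }r\leq r_1\leq t.
\end{equation}
Omitting $z$ from the notation, the Cauchy--Schwarz inequality gives
\begin{equation}\label{EQ:CS}
u(r)^2J(r)\leq2u(r_0)^2J(r)+2\int_r^{r_0}\frac{J(r)}{J(t)}\,dt\int_r^{r_0}|\partial_tu|^2J(t)\,dt.
\end{equation}
Integrating in $r$ and $z$ and using that $J$ is monotone, we get
\[
\int_{\hat\Sigma\setminus E_0}u^2\leq2r_0\int_{\partial E_0}u^2+2r_0^2\int_{\hat\Sigma}|\nabla u|^2.
\]
Together with \eqref{EQ:bulk}, this proves \eqref{EQ:Poincare}.

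For $r\leq r_1$, the first integral in \eqref{EQ:CS} is at most $\ell+2r_1\leq C\ell$, by \eqref{EQ:J}. Integrating over the half-necks only, we get
\[
\ell^{-2}\int_{\mathcal N}u^2\leq\frac2\ell\Big(\frac{r_1}{r_0}\Big)^{3/2}\int_{\partial E_0}u^2+C\int_{\hat\Sigma}|\nabla u|^2.
\]
Since $r_1\leq C\ell$, the first coefficient tends to $0$ as $\varepsilon\to0$ with $\delta$ and $r_0$ fixed. So \eqref{EQ:Hardy} follows from \eqref{EQ:bulk}.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{T:A}]
By \eqref{EQ:V} and Lemma \ref{L:Hardy}, every $u\in H^1(\Sigma)$ with $m(u)=0$ satisfies
\[
\int_\Sigma Vu^2\leq\big((n+1)\kappa C_\delta+C\delta^2\big)\int_\Sigma|\nabla u|^2.
\]
Choose first $\delta$ and then $\kappa$, both depending only on $n$, so that the bracket is at most $1/2$. For every $k$, the second variation $\int(|\nabla u|^2-Vu^2)$ is then positive definite on the hyperplane $\{m(u)=0\}$. It is negative on constants. Hence $\Sigma$ has index one and nullity zero.

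Since $J$ is monotone, the $h$-area of $\Sigma$ is at most $\vol(S^n)+r_0\vol(\partial E_0)$. The second term is at most $Ckr_0^n$, which is at most $C$ because the balls are disjoint. Multiplying the ambient metric by $\kappa/n$ gives $\Ric\geq n$. The resulting bounds on volume and area depend only on $n$.
\end{proof}

\section{Proof of Theorem \ref{T:B}}\label{S:B}

We use Proposition \ref{P:metric} with $k=2$, and choose the parameters anew. For a prime $p\geq3$, let $\mathcal G_p$ be the Cayley graph of $\mathrm{SL}_2(\mathbb F_p)$ with respect to the matrices $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. As a consequence of Selberg's theorem, these graphs are expanders \cite[Section 4.4]{Lu94}. That is, there is an absolute constant $C$ such that real functions on the vertices satisfy
\begin{equation}\label{EQ:expander}
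\sum_vm_v^2\leq C\sum_{\text{edges }vv'}(m_v-m_{v'})^2\qquad\text{whenever }\sum_vm_v=0.
\end{equation}
Take one copy of $\hat\Sigma$ for each vertex, and reglue the $i$-th neck along the edges of the $i$-th generator. This gives a connected cover $\Sigma^{(p)}\to\Sigma$ with $b_1(\Sigma^{(p)})=|\mathrm{SL}_2(\mathbb F_p)|+1$. We write $L=\Delta+V$ for the Jacobi operator of $\Sigma$ and for its lifts.

\begin{lemma}\label{L:covers}
The parameters $\delta,\varepsilon,\kappa$ can be chosen so that, for every $p$,
\begin{equation}\label{EQ:gap}
\int_{\Sigma^{(p)}}Vu^2\leq\frac12\int_{\Sigma^{(p)}}|\nabla u|^2
\end{equation}
holds on a hyperplane of $H^1(\Sigma^{(p)})$. In particular, $L$ has no eigenvalue in $(-\kappa,\kappa)$ on $\Sigma^{(p)}$.
\end{lemma}

\begin{proof}
As before, we may estimate with the unsmoothed metric. Let $m_v$ be the value of $m(u)$ on the copy of $\hat\Sigma$ at $v$, and consider the hyperplane $\sum m_v=0$. An edge $vv'$ corresponds to a neck with halves $N_v$ and $N_{v'}$. Let $|N|$ be the volume of a neck. Comparing $u(s,z)$ with $u(-s,z)$ gives
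\[
|N|(m_v-m_{v'})^2\leq C\Big(\int_{N_v}(u-m_v)^2+\int_{N_{v'}}(u-m_{v'})^2+\ell^2\int_{N_v\cup N_{v'}}|\nabla u|^2\Big).
\]
Sum over the edges. By \eqref{EQ:Hardy} and \eqref{EQ:expander}, we get $\ell^{-2}|N|\sum m_v^2\leq C\int|\nabla u|^2$. Applying Lemma \ref{L:Hardy} once more on each copy of $\hat\Sigma$, we obtain
\[
\ell^{-2}\int_{\text{necks}}u^2\leq C\int_{\Sigma^{(p)}}|\nabla u|^2,\qquad\int_{\Sigma^{(p)}}u^2\leq C'\int_{\Sigma^{(p)}}|\nabla u|^2.
\]
Here $C'$ depends on $n,\delta,\varepsilon$, but not on $p$ or $\kappa$. In view of \eqref{EQ:V}, choosing $\delta$, then $\varepsilon$, and then $\kappa$ small gives \eqref{EQ:gap}.

Since $V\geq\kappa$, testing with constants shows that the first eigenvalue of $-L$ is at most $-\kappa$. By \eqref{EQ:gap}, the second is at least $\kappa$.
\end{proof}

Fix these parameters, the resulting metric $g$, and an integer $d>n/2$. From now on constants may depend on $g$, but not on $p$. The covers all have the same local geometry. So Lemma \ref{L:covers} and local elliptic estimates show that $L^{-1}\colon H^d(\Sigma^{(p)})\to H^{d+2}(\Sigma^{(p)})$ is bounded uniformly in $p$. The embeddings $H^{d+2}\subset C^2$, and the usual product and composition estimates in $H^d$, are also uniform in $p$.

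Let $B\subset\Sigma$ be a small closed ball on which the Dirichlet eigenvalues of $-L$ are positive. In each $\Sigma^{(p)}$ mark one lift of $B$. For a function $\beta$ supported in $B$, let $\beta_p$ be its copy on the marked lift, extended by zero.

\begin{lemma}\label{L:Green}
There are a closed ball $B'\subset B$, a smooth function $\beta\geq0$ supported in the interior of $B'$, and a constant $K>0$ with the following property. For every $p$, the function $u_p=-L^{-1}\beta_p$ satisfies $u_p\geq K+3$ on the marked lift of $B'$, and $u_p\leq K$ on all other lifts of $B'$.
\end{lemma}

\begin{proof}
Let $B'$ be concentric with $B$, of small radius $b$, and normalise $\int\beta=1$. Solve $-L\Gamma=\beta$ in $B$ with $\Gamma=0$ on $\partial B$. The Dirichlet Green function is smooth off the diagonal, and comparable to $\mathrm{dist}^{2-n}$ near the centre of $B$. As $b\to0$, it follows that $\min_{B'}\Gamma\to\infty$, while $\Gamma$ and its derivatives remain bounded away from the centre.

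Fix a cutoff $\psi$, supported in the interior of $B$ and equal to $1$ near the centre. Then $-L(\psi\Gamma)=\beta+\omega$, where $\omega$ is bounded in $H^d$ independently of $b$. Hence $u_p=(\psi\Gamma)_p+L^{-1}\omega_p$, and $|L^{-1}\omega_p|\leq K$ with $K$ independent of $p$ and $b$. Now choose $b$ so that $\Gamma\geq2K+3$ on $B'$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{T:B}]
\emph{The metric.} Write $g=dt^2+g_t$ on a collar $(-2a,2a)\times\Sigma$. Let $\chi(t)$ be a cutoff supported in $(-2a,2a)$ and equal to $1$ on $[-a,a]$. Let $Z$ be a smooth convex function with $Z(z)=0$ for $z\leq K+1$ and $Z(z)=z-z_0$ for $z\geq K+2$, where $z_0=K+\frac32$. For small $\tau>0$ set
\[
g^\tau=dt^2+\exp(-2P/n)\,g_t,\qquad P(t,x)=\tau^2\chi(t)Z(t/\tau)\beta(x),
\]
and $g^\tau=g$ outside the collar. The function $P$ and its derivatives of order at most two are $O(\tau)$, except that $\partial_t^2P=\beta Z''(t/\tau)+O(\tau)$. By \eqref{EQ:Ric},
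\[
\Ric^{g^\tau}=\Ric^g+\beta Z''(t/\tau)\big(dt^2+\tfrac1ng_t\big)+O(\tau).
\]
Since $\beta Z''\geq0$, the metric $g^\tau$ has positive Ricci curvature for small $\tau$.

\emph{The immersions.} On $(-a,a)\times\Sigma^{(p)}$ consider the auxiliary metric
\[
\hat g=dt^2+\exp\big(-\tfrac2n(\tau t-z_0\tau^2)\beta_p\big)\,g_t,
\]
which depends smoothly on $\tau$ up to $\tau=0$. The $\hat g$-mean curvature of a graph $t=w(x)$ is
\[
-Lw-\tau\beta_p+\mathcal R(\tau,w).
\]
Here $\mathcal R$ is a smooth function of $x$ and $(\tau,w,\nabla w,\nabla^2w)$ which vanishes to second order where the latter variables vanish. Outside the marked lift of $B'$ it is independent of $\tau$ and lifted from $\Sigma$. On the marked lift it is independent of $p$. Writing $\|\cdot\|$ for the $H^{d+2}$-norm, we therefore have, for small arguments and uniformly in $p$,
\begin{align*}
\|\mathcal R(\tau,w)\|_{H^d}&\leq C(\tau+\|w\|)^2,\\
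\|\mathcal R(\tau,w)-\mathcal R(\tau,w')\|_{H^d}&\leq C(\tau+\|w\|+\|w'\|)\,\|w-w'\|.
\end{align*}
The norms $\|u_p\|$ are uniformly bounded. So for small $\tau$, independent of $p$, the map
\[
w\mapsto\tau u_p+L^{-1}\mathcal R(\tau,w)
\]
sends the ball $\|w-\tau u_p\|\leq\tau^{3/2}$ into the ball of half that radius, with Lipschitz constant at most $1/2$. Its fixed point $w_p$ is smooth by elliptic regularity, and its graph is $\hat g$-minimal. Moreover, $\|w_p\|_{C^2}\leq C\tau$ and $|w_p-\tau u_p|<\tau$. By Lemma \ref{L:Green},
\begin{equation}\label{EQ:sheets}
\begin{aligned}
w_p&>(K+2)\tau&&\text{on the marked lift of }B',\\
w_p&<(K+1)\tau&&\text{on the other lifts of }B'.
\end{aligned}
\end{equation}
Consequently $\hat g$ agrees with the pull-back of $g^\tau$ near the graph of $w_p$. The graph thus projects to a two-sided minimal immersion $\iota_p\colon\Sigma^{(p)}\to(S^{n+1},g^\tau)$.

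\emph{The index.} The induced metric and the Jacobi potential of $\iota_p$ can be computed from $\hat g$. They differ from those lifted from $\Sigma$ by $O(\tau)$ in $C^0$, uniformly in $p$. Since $V\geq\kappa$, for small $\tau$ the potential stays positive, and \eqref{EQ:gap} persists with $3/4$ in place of $1/2$. So $\iota_p$ has index one and nullity zero. We now fix $\tau$.

\emph{Injectivity.} Over a small ball in $\Sigma$, the function $w_p$ gives finitely many solutions of the minimal graph equation of $g^\tau$, one for each sheet. The difference of two of them solves a linear elliptic equation with smooth coefficients. By unique continuation, it vanishes either identically or only on a null set.

Suppose that two different sheets agree identically. Continue them along a path in $\Sigma$ whose lift takes the first sheet to the marked lift of $B'$. The second sheet arrives at another lift of $B'$, and the two still agree. This contradicts \eqref{EQ:sheets}. Hence $\iota_p$ is injective outside a null set. The area of its image is then the area of the graph, which tends to infinity with $p$.

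\emph{Openness.} The metric $g^\tau$ equals $g$ near $\Sigma$, and $\Sigma$ is non-degenerate by Lemma \ref{L:covers}. Let $g'$ be $C^\infty$-close to $g^\tau$. By the implicit function theorem, after pulling back by a diffeomorphism close to the identity we may assume that $\Sigma$ is $g'$-minimal.

Add the pull-back of $g'-g^\tau$ to $\hat g$. This changes the mean curvature operator by a term whose value at $w=0$ is supported in the marked lift of $B'$. Hence its $H^d$-norm and its Lipschitz constant on the ball above tend to $0$ as $g'\to g^\tau$, uniformly in $p$. The fixed point argument, the inequalities \eqref{EQ:sheets} and the index estimate therefore hold for all $g'$ in a neighbourhood of $g^\tau$ that does not depend on $p$.
\end{proof}

\appendix

\section{Smoothing a convex corner by convolution}\label{S:app}

Lemma \ref{L:glue} is a variant of Perelman's gluing lemma \cite{Pe97}; see also \cite{RW23}. We include a proof because we use the explicit formula, and because our jump in the second fundamental form is only semi-definite.

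\begin{proof}[Proof of Lemma \ref{L:glue}]
Smoothness and uniform convergence are clear. On $\{|t|\geq e\}$ the convolution involves only one side, so $g^e-g$ tends to $0$ in $C^2$ there. It remains to consider $|t|\leq e$, where $\zeta=1$ for small $e$.

We denote one-sided limits at $t=0$ by subscripts $\pm$, and set
\[
\Lambda=\II_--\II_+\geq0,\qquad\theta(t)=\int_{-\infty}^t\varrho_e.
\]
Uniformly in $|t|\leq e$, and together with derivatives along $S$,
\begin{align*}
g^e_t&=g_0+o(1),\\
(g^e_t)'&=(1-\theta)g'_-+\theta g'_++o(1),\\
(g^e_t)''&=(1-\theta)g''_-+\theta g''_+-2\varrho_e(t)\Lambda+o(1).
\end{align*}
The terms of \eqref{EQ:Ric} that are not affine in $g_t'$ and $g_t''$ form the quadratic expression $Q(\II)=|\II|^2dt^2+2\II^2-(\tr\II)\II$. It satisfies
\[
Q\big((1-\theta)\II_-+\theta\II_+\big)=(1-\theta)Q(\II_-)+\theta Q(\II_+)-\theta(1-\theta)Q(\Lambda).
\]
Put $\hat\Lambda=(\tr_{g^e_t}\Lambda)\,dt^2+\Lambda\geq0$. The Ricci tensor of $dt^2+g_t^e$ is then
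\[
(1-\theta)\Ric_-+\theta\,\Ric_++\varrho_e(t)\hat\Lambda-\theta(1-\theta)Q(\Lambda)+o(1).
\]
Since $\Lambda\geq0$, we have $Q(\Lambda)\leq C\hat\Lambda$ with $C$ independent of $e$. Since $\varrho$ is monotone on each side of $0$, we also have $\theta(1-\theta)\leq\min\{\theta,1-\theta\}\leq e\,\varrho_e(t)$. So the sum of the third and fourth terms is non-negative for $e\leq1/C$. As $\Ric_\pm>\kappa$ and $S$ is compact, the lemma follows.
\end{proof}

\end{document}
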